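\documentclass{article}
\usepackage{latexsym,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}{Definition}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PO}{P_{\mathsf O}}
\newcommand{\uO}{u_{\mathsf O}}
\newcommand{\wn}[1]{[\![#1]\!]}

\begin{document}

\title{Uniformly rotating solutions of the Einstein-Euler equations in strong gravitational fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The rotating fluid stars constructed so far in general relativity rotate slowly and lie near Newtonian ones. We show that a static spherical star of finite radius, however relativistic, belongs to a locally unique family of uniformly rotating, asymptotically flat solutions of the Einstein-Euler equations. The density may be any nondecreasing function of the pressure which is Lipschitz near the central value, so liquids and phase transitions are included. When the density has no interior jump we also go beyond slow rotation. At fixed maximal pressure the family extends to a connected set of stars along which the mass-shedding limit is approached or the lapse tends to zero, unless the set contains a non-spherical static star. The main a priori estimate says that a lower bound on the lapse controls all the coefficients of the spatial metric.
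\end{abstract}

\section{Introduction}

We study the Einstein-Euler equations
\begin{equation}\label{EE}
R_{\mu\nu}-\frac12g_{\mu\nu}R=8\pi T_{\mu\nu},\qquad T^{\mu\nu}=(\rho+P)U^\mu U^\nu-Pg^{\mu\nu},
\end{equation}
in units in which the speed of light and the gravitational constant are $1$. A pressure $\PO>0$ is fixed throughout, and we make two assumptions.

\medskip
{\bf (A): The density $\rho=\rho(P)$ is positive and nondecreasing on $]0,\PO]$, it is Lipschitz on some interval $[\PO-\delta,\PO]$, and the enthalpy
$$u=\int_0^P\frac{dP'}{\rho(P')+P'}$$
is finite.}

\medskip
{\bf (S): The regular solution of the Tolman-Oppenheimer-Volkoff equation with central pressure $\PO$ has finite radius.}

\medskip
Assumption (S) says only that there is a static star to start from; see \cite{RS,M98}. For the equations of state of \cite{M18}, which behave like $P=\mathsf A\rho^\gamma$ near the vacuum, (A) holds for every $\PO$. So does (S) if $4/3<\gamma<2$ \cite{M98}. Incompressible fluids satisfy both assumptions for every $\PO$.

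Let us review what is known. Heilig \cite{Heilig} constructed slowly rotating stars near Newtonian ones. Makino \cite{M18} obtained them by a post-Newtonian iteration on a bounded domain, for $6/5<\gamma<2$ and small central enthalpy. In \cite{M20} he constructed asymptotically flat metrics on the whole space under the same restrictions. For strong fields, Mars, Reina and Vera \cite{MRV} proved existence and uniqueness in second order perturbation theory, which justifies the scheme of Hartle \cite{Hartle}. They point to the nonlinear existence theorem near an arbitrary static star as the next aim. Beyond slow rotation there are the continuation theorems of Strauss and Wu \cite{SW} in the Newtonian theory. For relativistic fluid balls we know only of numerical results, for which see \cite{Meinel,SA}.

We seek the metric and the velocity in the form
\begin{gather}
ds^2=e^{2\nu}dt^2-\Pi^2e^{-2\nu}(d\phi-\omega dt)^2-e^{2\zeta-2\nu}(d\varpi^2+dz^2),\qquad \Pi=\varpi e^b,\label{metric}\\
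U=\frac{\partial_t+\Omega\,\partial_\phi}{e^\nu\sqrt{1-v^2}},\qquad v=\Pi e^{-2\nu}(\Omega-\omega).\label{vel}
\end{gather}
Here $\Omega$ is constant, and the potentials $\nu,b,\omega,\zeta$ are functions of $(\varpi,z)$, even in $z$. We write $\varpi=r\sin\theta$, $z=r\cos\theta$. The function $e^\nu$ is the lapse.

\begin{Definition}
A \emph{star} is a solution of \eqref{EE} on $\RR\times\RR^3$ of the form \eqref{metric}, \eqref{vel} with the following properties.

1) In Cartesian co-ordinates the metric belongs to $W^{2,p}_{\rm loc}$ for every $p<\infty$. In particular it is $C^1$ across the axis and across the surface of the fluid.

2) The fluid occupies a bounded connected open set $D\subset\RR^3$ which contains the origin and has a $C^1$ boundary. We have $|v|<1$ on $\overline D$ and $u>0$ in $D$. On $\partial D$ we have $u=0$ and the physical vacuum condition $\nabla u\ne0$.

3) For some constants $M,J$, and with the corresponding decay of derivatives,
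\begin{equation}\label{AF}
\nu=-\frac Mr+O(r^{-2}),\quad \omega=\frac{2J}{r^3}+O(r^{-4}),\quad b,\zeta=O(r^{-2})\qquad(r\to\infty).
\end{equation}
\end{Definition}

Our first result removes the weak field hypothesis.

\begin{Theorem}\label{T1}
Assume (A) and (S). There is $\Omega_0>0$ such that for $|\Omega|<\Omega_0$ there is a star with angular velocity $\Omega$ and maximal pressure $\PO$. It depends continuously on $\Omega$, and it is the static star when $\Omega=0$. It is the only such star near the static one in the topology of \S4.

Its pressure decreases strictly along each ray from the origin. Its surface and, locally uniformly, its potentials $\nu,b,\zeta$ differ from the static ones by $O(\Omega^2)$. If $\rho$, extended by $0$ to $u\le0$, is a H\"older function of $u$, then the potentials are of class $C^{2,\alpha}$.
\end{Theorem}

No stability or non-degeneracy of the static star is assumed. The second result removes the smallness of $\Omega$. We denote by $|\nabla u|_g=e^{\nu-\zeta}|\nabla u|$ the magnitude of the acceleration of the fluid.

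\begin{Theorem}\label{T2}
Assume moreover that $\rho$ is continuous on $]0,\PO]$; we allow $\rho(+0)>0$. Then the stars of Theorem \ref{T1} with $\Omega\ge0$ belong to a connected set $\mathcal C$ of stars with maximal pressure $\PO$, each with $\overline D$ diffeomorphic to a ball, such that at least one of the following holds.

(a) \emph{Mass shedding:} $\ \inf_{\mathcal C}\min_{\overline D}\,(u+|\nabla u|_g)=0$.

(b) \emph{Collapse of the lapse:} $\ \inf_{\mathcal C}\inf_{\RR^3}e^\nu=0$.

(c) $\mathcal C$ contains a static star which is not spherically symmetric.
\end{Theorem}

In case (a) there are fluid particles whose pressure and acceleration both tend to zero, so that they approach free orbital motion. Case (b) is the behaviour seen in a black hole limit. Masood-ul-Alam \cite{MuA} proved that a static, asymptotically flat fluid star with a positive, nondecreasing, piecewise $C^1$ density $\rho(P)$ is spherically symmetric. For such equations of state only (a) and (b) remain. His theorem is not used in our proofs.

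The article is organized as follows. In \S2 we replace \eqref{EE} by four Poisson equations and recover the remaining equations from Liouville's theorem. This takes the place of the Gronwall argument of \cite[Lemma 1]{M18}. That such constraints satisfy Cauchy-Riemann equations was observed by Wiseman \cite{Wiseman}. In \S3 we show that the linearized system has no kernel. The quantity used there is Hartle's variable \cite{Hartle}, and a related uniqueness result, in another gauge and for smoother data, is part of \cite{MRV}. In \S4 we set up a fixed point problem. Its operator need not be differentiable, so in \S5 we prove Theorem \ref{T1} by an injectivity estimate and Borsuk's theorem. The a priori estimates are in \S6. In \S7 we prove Theorem \ref{T2} by the continuation method of Leray, Schauder and Rabinowitz \cite{Rab}, which was applied to Newtonian stars in \cite{SW}. Open questions are discussed in \S8.

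\section{Basic equations}

Put $\rho(P)=\rho(\PO)$ for $P>\PO$. This extension does not affect the results, because the pressure of our solutions never exceeds $\PO$. We regard $\rho$ and $P$ as functions of $u\in\RR$ which vanish for $u\le0$. Then $\rho$ is bounded and nondecreasing, $P$ is locally Lipschitz, and $dP/du=\rho+P$. Let $\uO$ be the enthalpy at $\PO$. There is $u_*\in\,]0,\uO[$ such that $\rho$ is Lipschitz on $[u_*,\infty[$.

The potentials are extended to the $(\varpi,z)$-plane as even functions of $\varpi$, so that $\Pi$ is odd. The symbols $\nabla,\dv,\triangle$ refer to this plane. We also view the potentials as axisymmetric functions on $\RR^n$, $2\le n\le5$, where the divergence is written $\dv_n$ and the Laplacian is
$$\triangle_n=\partial_\varpi^2+\frac{n-2}{\varpi}\partial_\varpi+\partial_z^2 .$$
Put
$$\mu=\zeta-\nu,\quad \vartheta=\Omega-\omega,\quad E=\Pi^3e^{-4\nu},\quad \sigma=\frac{\rho+P}{1-v^2},\quad \partial=\frac12(\partial_z-i\partial_\varpi).$$
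Outside $D$ we set $\rho=P=\sigma=0$.

The Euler equations say that
\begin{equation}\label{Ber}
u+\nu+\tfrac12\log(1-v^2)=\text{Const.}\quad\text{in }D.
\end{equation}
Off the axis the Einstein equations are equivalent to the system
\begin{subequations}\label{sys}
\begin{align}
\triangle\Pi&=16\pi e^{2\mu}P\,\Pi,\label{eqPi}\\
\dv(\Pi\nabla\nu)&=\Pi S,\qquad S:=4\pi e^{2\mu}\big(\sigma(1+v^2)+2P\big)+\frac{E}{2\Pi}|\nabla\vartheta|^2,\label{eqnu}\\
\dv(E\nabla\vartheta)&=16\pi Ee^{2\mu}\sigma\vartheta,\label{eqom}\\
\triangle\zeta&=8\pi e^{2\mu}(P+\sigma v^2)+\frac{3E}{4\Pi}|\nabla\vartheta|^2-|\nabla\nu|^2,\label{eqze}
\end{align}
\end{subequations}
together with the complex constraint
\begin{equation}\label{Q}
Q:=\partial^2\Pi-2\partial\zeta\,\partial\Pi+2\Pi(\partial\nu)^2-\tfrac12E(\partial\vartheta)^2=0 .
\end{equation}
These are the standard equations in quasi-isotropic co-ordinates \cite{BW,Gour}. The first three are the components along the Killing fields. Given these, \eqref{eqze} and \eqref{Q} are the trace and the trace-free part of the components in the meridian plane.

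It is convenient to normalize at the origin instead of at infinity. Rescaling $t$ and $(\varpi,z)$, we make the constant in \eqref{Ber} zero and $b(0)=\zeta(0)=0$. We write $\vartheta=\sqrt\lambda\,e^\tau$ with $\tau(0)=0$ and a parameter $\lambda\ge0$. The unknown is $w=(\nu,b,\tau,\zeta)$, and
\begin{equation}\label{Psi}
v^2=\lambda\varpi^2e^{2b+2\tau-4\nu},\qquad \Psi:=e^{2\nu}(1-v^2),\qquad u=-\tfrac12\log\Psi .
\end{equation}
The system \eqref{sys} then follows from
\begin{subequations}\label{red}
\begin{align}
\triangle_3\nu&=4\pi e^{2\mu}\big(\sigma(1+v^2)+2P\big)+\tfrac12v^2|\nabla\tau|^2-\nabla b\cdot\nabla\nu,\\
\triangle_4b&=16\pi e^{2\mu}P-|\nabla b|^2,\\
\triangle_5\tau&=16\pi e^{2\mu}\sigma-\nabla(3b-4\nu+\tau)\cdot\nabla\tau,\label{redtau}\\
\triangle_2\zeta&=8\pi e^{2\mu}(P+\sigma v^2)+\tfrac34v^2|\nabla\tau|^2-|\nabla\nu|^2 .
\end{align}
\end{subequations}
We look for $C^1$ solutions with
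\begin{equation}\label{decay}
\nabla\nu=O(r^{-3/2}),\quad\nabla b=O(r^{-2}),\quad\nabla\tau=O(r^{-3}),\quad\nabla\zeta=O(r^{-1/2}).
\end{equation}
Thus $\nu,b,\tau$ have limits $\nu_\infty,b_\infty,\tau_\infty$ at infinity.

The function $\Psi$ is below $1$ also far from the axis, so the fluid region has to be selected. We call $(w,\lambda)$ \emph{admissible} if $\Psi(0)<1$, the component $D$ of $\{\Psi<1\}$ containing the origin is bounded, $\Psi>0$ on $\overline D$, and $\nabla\Psi\ne0$ on $\partial D$. The matter terms in \eqref{red} are those given by $u$ in $D$, and are zero elsewhere.

We shall use the elementary estimate for the Newtonian kernel $\Gamma_n$: with $\langle r\rangle=\sqrt{1+r^2}$,
\begin{equation}\label{Newt}
|f|\le\langle r\rangle^{-j},\quad 1<j\ne n\quad\Longrightarrow\quad|\nabla\Gamma_n*f|\le C\langle r\rangle^{1-\min(j,n)} .
\end{equation}

\begin{Proposition}\label{Pcon}
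Let $(w,\lambda)$ be an admissible $C^1$ solution of \eqref{red}, \eqref{decay}, even in $\varpi$ and $z$, with $b(0)=\tau(0)=\zeta(0)=0$. Then $Q=0$, and $\zeta=b$ on the axis. After a rescaling the solution is a star with
\begin{equation}\label{Om}
\Omega=\sqrt\lambda\,e^{\tau_\infty-\nu_\infty}.
\end{equation}
\end{Proposition}

{\bf Proof.} The right-hand sides of \eqref{red} are locally bounded, so $w\in W^{2,p}_{\rm loc}$ for all $p<\infty$. By the inequalities of H\"older and Hardy this class does not depend on the dimension $n$ in which an even function is viewed. Since $P$ is Lipschitz, \eqref{eqPi} gives $\Pi\in W^{3,p}_{\rm loc}(\RR^2)$. Hence $Q\in W^{1,p}_{\rm loc}(\RR^2)$.

For real $A,f$ we have $4\bar\partial\big(A(\partial f)^2\big)=2\partial f\dv(A\nabla f)-\partial A\,|\nabla f|^2$. Therefore
\begin{align}
4\bar\partial Q={}&(\partial-2\partial\zeta)\triangle\Pi-2\partial\Pi\,(\triangle\zeta+|\nabla\nu|^2)+4\partial\nu\dv(\Pi\nabla\nu)\nonumber\\
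&-\partial\vartheta\dv(E\nabla\vartheta)+\tfrac12\partial E\,|\nabla\vartheta|^2 .\label{dbar}
\end{align}
Insert \eqref{sys}. The terms with $|\nabla\vartheta|^2$ cancel because $\partial E=E(3\partial\Pi/\Pi-4\partial\nu)$. What remains is
$$4\bar\partial Q=16\pi e^{2\mu}\Pi\Big[\partial P+(\rho+P)\,\partial\big(\nu+\tfrac12\log(1-v^2)\big)\Big],$$
which vanishes by \eqref{Psi}. So $Q$ is an entire function of $z+i\varpi$.

Outside $D$ the function $e^b$ is harmonic in $\RR^4$, so $\nabla b=O(r^{-3})$ and $\nabla^2b=O(r^{-4})$. By \eqref{Newt} we have $\nabla\nu=O(r^{-2})$ and, after two applications, $\nabla\tau=O(r^{-4})$. Thus $Q=-2\partial\zeta\,\partial\Pi+O(r^{-3})$ tends to $0$, and $Q=0$ by Liouville's theorem. It follows that $\nabla\zeta=O(r^{-3})$. On the axis $Q=\frac i2e^b\partial_z(\zeta-b)$, so $\zeta=b$ there. In particular $\zeta\to b_\infty$ at infinity.

Now replace $t$ by $e^{\nu_\infty}t$ and $(\varpi,z)$ by $e^{b_\infty-\nu_\infty}(\varpi,z)$. The potentials become
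\begin{equation}\label{resc}
\nu-\nu_\infty,\quad b-b_\infty,\quad\zeta-b_\infty,\quad\omega=\Omega-\sqrt\lambda\,e^{\tau-\nu_\infty}.
\end{equation}
The functions $\triangle_3\nu=O(r^{-5})$ and $\triangle_5\omega=O(r^{-6})$ are even, which gives \eqref{AF}. Interior estimates give the decay of the derivatives.

The spatial metric is $e^{2b-2\nu}|dx|^2+e^{-2\nu}(e^{2\zeta}-e^{2b})(d\varpi^2+dz^2)$. The factor $e^{2\zeta}-e^{2b}$ vanishes on the axis together with its gradient. By Hardy's inequality its products with $x_ix_j/\varpi^2$, $i,j=1,2$, are in $W^{2,p}_{\rm loc}$. So the metric has the required regularity, and \eqref{EE} holds almost everywhere. $\square$

\medskip
Conversely, a star with $\Omega>0$ has $0<\omega<\Omega$ by the maximum principle for \eqref{eqom}, and so it arises in this way. The sign of $\Omega$ is changed by $\phi\mapsto-\phi$.

\section{Linearization at the static star}

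Write the static star of (S), with its Schwarzschild exterior, in isotropic co-ordinates and normalize it as in \S2. This gives radial functions $\bar\nu\in C^{1,1}$ and $\bar b=\bar\zeta\in C^2$, with $\bar u=-\bar\nu$ and $d\bar\nu/dr>0$ for $r>0$. Let $\bar r$ be its radius. Let $e^{\bar\tau}$ be the regular radial solution of the linear equation \eqref{eqom} with value $1$ at the origin. It is increasing and bounded. Then $\bar w=(\bar\nu,\bar b,\bar\tau,\bar\zeta)$ is an admissible solution of \eqref{red}, \eqref{decay} with $\lambda=0$.

Put $V(\nu)=16\pi e^{-2\nu}P(-\nu)$, so that $V'=-16\pi e^{-2\nu}(\rho+3P)$. Below, $V$ and $V'$ are evaluated at $\bar\nu$. By $V''$ we mean the radial measure $(d\bar\nu/dr)^{-1}\,dV'(\bar\nu(r))/dr$, which is a bounded function near $r=0$ by (A). At $\lambda=0$ the function $\tau$ drops out of the other three equations, and their linearization is
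\begin{subequations}\label{lin}
\begin{align}
\triangle_3\dot\nu+\nabla\bar b\cdot\nabla\dot\nu+\nabla\dot b\cdot\nabla\bar\nu&=-\tfrac14e^{2\bar\zeta}(V''\dot\nu+2V'\dot\zeta),\\
\triangle_4\dot b+2\nabla\bar b\cdot\nabla\dot b&=e^{2\bar\zeta}(V'\dot\nu+2V\dot\zeta),\\
\triangle_2\dot\zeta+2\nabla\bar\nu\cdot\nabla\dot\nu&=\tfrac12e^{2\bar\zeta}(V'\dot\nu+2V\dot\zeta).
\end{align}
\end{subequations}

\begin{Proposition}\label{Pker}
Let $\dot\nu,\dot b,\dot\zeta\in W^{1,6}_{\rm loc}(\RR^2)$ be even in $\varpi$ and $z$, vanish at the origin, decay as in \eqref{decay}, and satisfy \eqref{lin} in the sense of distributions on $\RR^3,\RR^4,\RR^2$ respectively. Then they vanish identically.
\end{Proposition}

{\bf Proof.} By elliptic regularity $\dot b,\dot\zeta\in W^{2,6}_{\rm loc}(\RR^2)\subset C^1$. Put $\eta=\dot\zeta-\dot b$.

\emph{Step 1: the constraints.} Introduce the residuals
\begin{gather*}
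\mathcal E_1=\triangle\Pi-Ve^{2\zeta}\Pi,\qquad\mathcal E_2=\triangle\zeta+|\nabla\nu|^2-\tfrac12Ve^{2\zeta},\\
\mathcal E_3=\dv(\Pi\nabla\nu)+\tfrac14V'e^{2\zeta}\Pi .
\end{gather*}
For $\vartheta=0$, \eqref{dbar} reads $4\bar\partial Q=(\partial-2\partial\zeta)\mathcal E_1-2\partial\Pi\,\mathcal E_2+4\partial\nu\,\mathcal E_3$. The residuals vanish at the static star. So the linearizations, with $\dot\Pi=\bar\Pi\dot b$, satisfy
$$4\bar\partial\dot Q=(\partial-2\partial\bar\zeta)\dot{\mathcal E}_1-2\partial\bar\Pi\,\dot{\mathcal E}_2+4\partial\bar\nu\,\dot{\mathcal E}_3 .$$
For smooth variations this follows from the Leibniz rule and $\partial V'=V''\partial\bar\nu$. It extends to our variations by approximation, since $\partial\bar\nu$ is Lipschitz.

By \eqref{lin} the $\dot{\mathcal E}_i$ vanish on $\RR^2$. For $\dot{\mathcal E}_3$ this is seen by testing on each half plane; no boundary term arises, since smooth functions of $(\varpi,z)$ are Lipschitz on $\RR^3$. So $\dot Q$ is entire. Outside the star $e^{\bar b}\dot b$ is harmonic in $\RR^4$, whence $\dot Q=-2\partial\dot\zeta\,\partial\bar\Pi+O(r^{-5/2})$. We conclude that $\dot Q=0$ and $\nabla\dot\zeta=O(r^{-5/2})$.

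Let $s=\log r$, and let a prime on a radial function denote $d/ds$. Put
$$f=1+\bar b',\qquad h=\bar\nu'>0,\qquad q=r^2e^{2\bar\zeta}V,\qquad\kappa=-\tfrac14r^2e^{2\bar\zeta}V' .$$
The static equations and the constraint give
\begin{equation}\label{bg}
f'=f^2-1-2h^2,\qquad q=2(f^2-1-h^2),\qquad\kappa=h'+fh .
\end{equation}
The last two equations of \eqref{lin} and the equation $\dot Q=0$ become
\begin{subequations}
\begin{align}
\dot b_{ss}+2f\dot b_s+\dot b_{\theta\theta}+2\cot\theta\,\dot b_\theta&=2q\dot\zeta-4\kappa\dot\nu,\label{pa}\\
\dot\zeta_{ss}+\dot\zeta_{\theta\theta}+2h\dot\nu_s&=q\dot\zeta-2\kappa\dot\nu,\label{pb}\\
\dot b_{ss}-\dot b_{\theta\theta}-2f\dot\zeta_s+2\cot\theta\,\eta_\theta+4h\dot\nu_s&=0,\label{pc}\\
\dot b_{s\theta}-\cot\theta\,\eta_s-f\dot\zeta_\theta+2h\dot\nu_\theta&=0.\label{pd}
\end{align}
\end{subequations}
By \eqref{pd}, $\cot\theta\,\eta_s$ is locally integrable up to $\theta=0,\pi$. As $\eta_s$ is continuous, it vanishes there. So $\eta=0$ on the axis. Forming $\eqref{pb}-\frac12\eqref{pa}-\frac12\eqref{pc}$ and $\frac12\eqref{pa}-\frac12\eqref{pc}$, we get
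\begin{align}
\eta_{ss}+f\eta_s+\dot\zeta_{\theta\theta}-\cot\theta\,\dot\zeta_\theta&=0,\label{pe}\\
f(\dot\zeta+\dot b)_s+\dot b_{\theta\theta}+\cot\theta\,(\dot b_\theta-\eta_\theta)-2h\dot\nu_s&=q\dot\zeta-2\kappa\dot\nu .\label{pf}
\end{align}

\emph{Step 2: a maximum principle for each mode.} Let $\langle F,G\rangle=\int_0^\pi FG\sin\theta\,d\theta$. Let $Y(\theta)$ be the Legendre polynomial in $\cos\theta$ of even degree $l\ge2$. Put $L=l(l+1)$ and $T=Y_{\theta\theta}-\cot\theta\,Y_\theta$. Then
$$T=-LY-2\cot\theta\,Y_\theta,\qquad T_\theta+2\cot\theta\,T=-(L-2)Y_\theta .$$
Denote by $\nu_l,b_l,\zeta_l$ the products of $\dot\nu,\dot b,\dot\zeta$ with $Y$, and put $\chi=\langle\eta,T\rangle/(L(L-2))$. Integration by parts gives
\begin{gather*}
\langle\dot\zeta_{\theta\theta}-\cot\theta\,\dot\zeta_\theta,T\rangle=L(L-2)\zeta_l,\qquad
\langle\cot\theta\,\eta,Y_\theta\rangle=-\tfrac L2\big((L-2)\chi+\zeta_l-b_l\big),\\
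\langle\cot\theta\,\eta_\theta,Y\rangle=\zeta_l-b_l-\langle\cot\theta\,\eta,Y_\theta\rangle .
\end{gather*}
Testing \eqref{pe} with $T$, \eqref{pd} with $Y_\theta$ and \eqref{pf} with $Y$, we obtain
\begin{subequations}
\begin{gather}
\chi''+f\chi'+\zeta_l=0,\label{ma}\\
\tfrac12(\zeta_l+b_l)'+\tfrac12(L-2)\chi'-f\zeta_l+2h\nu_l=0,\label{mb}\\
f(\zeta_l+b_l)'-\tfrac12(L-2)(\zeta_l+b_l+L\chi)-(2+q)\zeta_l-2h\nu_l'+2\kappa\nu_l=0.\label{mc}
\end{gather}
\end{subequations}
Put
$$H=\tfrac12(\zeta_l+b_l+L\chi)+f\chi',\qquad Z=\nu_l+h\chi' .$$
By \eqref{ma}, \eqref{mb} and \eqref{bg} we have $H'=-2hZ$. In \eqref{mc} eliminate $(\zeta_l+b_l)'$ by \eqref{mb}, and write $\nu_l'=Z'-h'\chi'+h(f\chi'+\zeta_l)$. The remaining multiples of $\zeta_l$ cancel by \eqref{bg}, and we find $(L-2)H=2(h'-fh)Z-2hZ'$. Hence
\begin{equation}\label{key}
(\Lambda H')'=(L-2)\Lambda H,\qquad\Lambda=e^{s+\bar b}h^{-2}>0 .
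\end{equation}
The functions $\dot b,\dot\zeta$ have limits as $s\to\pm\infty$, and $r\nabla\eta$ tends to $0$ at both ends. So $H\to0$ at both ends. Since $L>2$, the maximum principle gives $H=0$, and then $Z=0$.

\emph{Step 3: $\eta=0$.} Put $\psi=\sin\theta\int_{\pi/2}^\theta\eta\,d\theta'/\sin\theta'$. This function is bounded on the strip $\RR\times[0,\pi]$, vanishes on its sides, and has $\psi_{\theta\theta}$ locally bounded. From $\eta=\psi_\theta-\cot\theta\,\psi$ we get
$$\langle\psi,Y_\theta\rangle=L\chi,\qquad\zeta_l-b_l=2\langle\psi_\theta,Y\rangle+L\chi .$$
On the other hand, $H=0$ and \eqref{ma} give $\zeta_l-b_l=-2\chi''+L\chi$. So $\chi''+\langle\psi_\theta,Y\rangle=0$, that is,
$$\langle\psi,Y_\theta\rangle''+\langle\psi_{\theta\theta},Y_\theta\rangle=0 .$$
For odd $l$ this holds by parity. The functions $Y_\theta$, $l\ge1$, are complete, so $\psi$ is harmonic in the strip. Hence $\psi=0$, and $\eta=0$. Then $\chi=0$ and $\nu_l=b_l=\zeta_l=0$ for all $l\ge1$.

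\emph{Step 4: the radial part.} Now $\dot\nu$ and $\dot b=\dot\zeta$ are radial and vanish at $0$. Near $0$ the coefficients of \eqref{lin} are bounded. Integrating the first two equations, we see that $k(r)=\sup_{[0,r]}(|\dot\nu_r|+|\dot b_r|)$ satisfies $k(r)\le Crk(r)$. So the solution vanishes near $0$. For $r>0$, \eqref{pc} and \eqref{pf} form a linear system of ordinary differential equations for $(\dot\nu,\dot b,\dot b')$ with locally bounded coefficients, because $h>0$. So the solution vanishes everywhere. $\square$

\section{Functional spaces}

\subsection{The fixed point problem}

Let $X_k$ be the Banach space of $C^1$ functions on $\RR^2$, even in $\varpi$ and $z$, with the norm $|f(0)|+\sup\langle r\rangle^k|\nabla f|$. To the four unknowns we attach the following numbers.
$$\begin{array}{c|cccc}&\nu&b&\tau&\zeta\\\hline n&3&4&5&2\\k&3/2&2&3&1/2\\j&7/2&7/2&9/2&3\end{array}$$
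Let $\mathfrak X$ be the space of $w=(\nu,b,\tau,\zeta)$ with components in the respective $X_k$ and $b(0)=\tau(0)=\zeta(0)=0$. For $w\in\mathfrak X$ the right-hand sides of \eqref{red} are $O(r^{-j})$. In each column $\min(j,n)-1>k$.

Let $\mathfrak O\subset\mathfrak X\times[0,\infty[$ be the set of admissible pairs. Since $\nabla\Psi\ne0$ on $\partial D$, a small change of $(w,\lambda)$ produces a small $C^1$ deformation of $D$. So $\mathfrak O$ is relatively open, and the diffeomorphism type of $\overline D$ is locally constant on it.

Put $\mathcal K_nf(x)=\int_{\RR^n}(\Gamma_n(x-y)-\Gamma_n(y))f(y)\,dy$, where $\triangle_n\Gamma_n=\delta$. Define $\mathcal F:\mathfrak O\to\mathfrak X$ by applying $\mathcal K_n$ to the four right-hand sides of \eqref{red}, and then adding to the first component the constant
$$\nu(0)+\max_{\overline D}u-\uO .$$
A harmonic function whose gradient tends to $0$ is constant. So $w=\mathcal F(w,\lambda)$ holds if and only if $w$ solves \eqref{red} and $\max_{\overline D}u=\uO$. By Proposition \ref{Pcon}, fixed points are stars with maximal pressure $\PO$. We topologize the stars by $(w,\lambda)$. Note that $\bar w=\mathcal F(\bar w,0)$.

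\subsection{A weaker norm and compactness}

Let $B_R$ denote the disk of radius $R$ about the origin, and fix $R=2\bar r$. Put
$$\wn{f}_k=|f(0)|+\Big(\int_{B_{2R}}|\nabla f|^{30}|\varpi|^3d\varpi\,dz\Big)^{1/30}+\sup_{r\ge2R}r^k|\nabla f|,$$
and let $\wn w$ be the sum of these norms over the components. By Morrey's inequality in $\RR^5$, $\wn w$ controls $\sup_{B_{2R}}|w|$, and hence also $\sup_{\RR^2}(|\nu|+|b|+|\tau|)$. By H\"older's inequality it controls $\|\nabla w\|_{L^6(B_{2R})}$.

\begin{Lemma}\label{Lpot}
Let $(n,k,j)$ be a column of the table, and let $f$ be even in $\varpi$ and $z$.

(i) The functions $\mathcal K_nf$ with $\|f\|_{L^6(B_{2R})}+\sup_{r\ge2R}r^j|f|\le1$ form a precompact set in $X_k$.

(ii) Let $0<r_*<R$. The functions $\mathcal K_nf$ with $f$ bounded, supported in $r_*\le r\le R$, and $\sup_\theta\int|f|\,dr\le1$ form a precompact set for $\wn{\cdot}_k$.
\end{Lemma}

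{\bf Proof.} (i) Since $6>n$, the gradients are locally bounded in a H\"older norm. By \eqref{Newt} they decay uniformly at a rate faster than $r^{-k}$.

(ii) On every ball of radius $\delta$ in $\RR^n$ we have $\int|f|\le C\delta^{n-1}$. By \cite[Lemma 7.20]{GT} the gradients $\nabla\Gamma_n*f$ are bounded in $L^p_{\rm loc}(\RR^n)$ for every $p<\infty$. They are precompact in $L^1_{\rm loc}(\RR^n)$, being convolutions of a bounded set of $L^1$ with a locally integrable kernel. So they are precompact in $L^{30}_{\rm loc}(\RR^n)$, and $|\varpi|^3\le C|\varpi|^{n-2}$ on $B_{2R}$. For $r>R$ the potentials are harmonic, with gradients $O(r^{1-n})$, and $n-1>k$. $\square$

\medskip
By (i), each point of $\mathfrak O$ has a neighbourhood which $\mathcal F$ maps into a compact set. Moreover $\mathcal F$ is continuous at $(w,\lambda)$ provided that
\begin{equation}\label{null}
\{x\in D:\ \rho\text{ is discontinuous at }u(x)\}\quad\text{has measure zero}.
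\end{equation}
Indeed, along a sequence tending to $(w,\lambda)$ the right-hand sides of \eqref{red} then converge almost everywhere and are dominated by $C\langle r\rangle^{-j}$. Compactness turns this into convergence in $\mathfrak X$.

\section{Existence of solutions}

Fix $r_*>0$ such that $\bar u>u_*$ on $\overline{B_{r_*}}$. Let $\mathfrak B_\delta$ be the closed ball of radius $\delta$ about $\bar w$ in $\mathfrak X$. For small $\delta$ and $(w,\lambda)\in\mathfrak B_\delta\times[0,\delta]$ we have $v^2\le1/2$ on $B_R$ and
\begin{equation}\label{mono}
u>u_*\ \ (r\le r_*),\qquad\partial_ru\le-c<0\ \ (r_*\le r\le R),\qquad u<0\ \ (r=R).
\end{equation}
So $(w,\lambda)$ is admissible, $D=\{u>0\}\cap B_R$, and \eqref{null} holds. Thus $\mathcal F$ is continuous and compact on $\mathfrak B_\delta\times[0,\delta]$. Put $\mathcal G(w,\lambda)=w-\mathcal F(w,\lambda)$.

\begin{Proposition}\label{Pinj}
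There are $\delta,C>0$ such that for $(w_i,\lambda_i)\in\mathfrak B_\delta\times[0,\delta]$, $i=1,2$,
\begin{equation}\label{inj}
\wn{w_1-w_2}\le C\big(\wn{\mathcal G(w_1,\lambda_1)-\mathcal G(w_2,\lambda_2)}+|\lambda_1-\lambda_2|\big).
\end{equation}
\end{Proposition}

{\bf Proof.} Otherwise there are two sequences $(w_i,\lambda_i)\to(\bar w,0)$, whose index we suppress, such that $d=\wn{w_1-w_2}>0$ and
\begin{equation}\label{contra}
\wn{\mathcal G(w_1,\lambda_1)-\mathcal G(w_2,\lambda_2)}+|\lambda_1-\lambda_2|=o(d).
\end{equation}
In particular $|u_1-u_2|\le Cd$ on $B_R$.

Take the difference of the right-hand sides of \eqref{red} for $i=1,2$ and divide by $d$. All the resulting terms are bounded in the norm of Lemma \ref{Lpot}(i), except for bounded multiples of
$$\varrho=d^{-1}\big(\rho(u_1)-\rho(u_2)\big)1_{B_R}.$$
On $B_{r_*}$ the function $\varrho$ is bounded, because $\rho$ is Lipschitz on $[u_*,\infty[$. Let $d\rho(t)$ be the Stieltjes measure of $\rho$. On each ray \eqref{mono} gives
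$$\int_{r_*}^R|\varrho|\,dr\le\frac1d\int\big|\{r\in[r_*,R]:|u_1-t|\le Cd\}\big|\,d\rho(t)\le C .$$
So Lemma \ref{Lpot}(ii) applies to the rest of $\varrho$. Together with \eqref{contra}, this shows that a subsequence of $(w_1-w_2)/d$ converges for $\wn\cdot$ to some $\dot w=(\dot\nu,\dot b,\dot\tau,\dot\zeta)$ with $\wn{\dot w}=1$.

Since $\lambda_i\to0$ and $\lambda_1-\lambda_2=o(d)$, the terms containing $v^2$ do not contribute to the limit. In particular $(u_1-u_2)/d\to-\dot\nu$ uniformly on $B_R$.

The value of the first component of $\mathcal G$ at the origin is $\uO-\max u$. So $\max u_1-\max u_2=o(d)$. This difference lies between the values of $u_1-u_2$ at maximum points of $u_1$ and of $u_2$, and those points tend to the origin. Hence $\dot\nu(0)=0$.

Next we find the limit of $\varrho$. On a fixed ray let $r_i(t)$ and $r(t)$ solve $u_i=t$ and $\bar u=t$. Away from the origin $u_i\to\bar u$ in $C^1$ and $\bar u_r<0$. So for continuous $\varphi$ with compact support in $]0,R[$,
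$$\int\varphi\varrho\,dr=\int\frac1d\int_{r_2(t)}^{r_1(t)}\varphi\,dr\,d\rho(t)\longrightarrow-\int\frac{\varphi\,\dot\nu}{|\bar u_r|}\Big|_{r=r(t)}d\rho(t),$$
boundedly in $\theta$. No mass concentrates at the origin, where $\varrho$ is bounded. This limit is the measure which enters $V''\dot\nu$. The difference quotient of $P$ converges boundedly and almost everywhere to $-(\rho+P)\dot\nu$, and the other terms are smooth functions of $w$ and $\nabla w$. Therefore $(\dot\nu,\dot b,\dot\zeta)$ solves \eqref{lin}, and it vanishes by Proposition \ref{Pker}.

The limit of \eqref{redtau} is now
$$\triangle_5\dot\tau+\nabla(3\bar b-4\bar\nu+2\bar\tau)\cdot\nabla\dot\tau=0 .$$
As $\dot\tau$ has a limit at infinity, it is constant by the maximum principle, and $\dot\tau(0)=0$. This contradicts $\wn{\dot w}=1$. $\square$

\medskip
{\bf Proof of Theorem \ref{T1}.} By \eqref{inj}, $\mathcal G(\cdot,0)$ is injective on $\mathfrak B_\delta$. So the maps
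$$y\longmapsto\mathcal G\Big(\bar w+\frac y{1+t},0\Big)-\mathcal G\Big(\bar w-\frac{ty}{1+t},0\Big),\qquad0\le t\le1,$$
do not vanish for $\|y\|=\delta$. They are compact perturbations of the identity, and the map with $t=1$ is odd. By Borsuk's theorem \cite{Deim},
\begin{equation}\label{deg}
\deg\big(\mathcal G(\cdot,0),\operatorname{int}\mathfrak B_\delta,0\big)\ \text{is odd}.
\end{equation}
By compactness $\mathcal G(\cdot,\lambda)$ has no zero on $\partial\mathfrak B_\delta$ for small $\lambda$. It therefore has a zero $w(\lambda)$ in $\mathfrak B_\delta$. By \eqref{inj} this zero is unique and is Lipschitz in $\lambda$ for $\wn\cdot$. By compactness and uniqueness it is continuous in $\mathfrak X$.

Proposition \ref{Pcon} turns $w(\lambda)$ into a star. The numbers $\nu_\infty,b_\infty,\tau_\infty$ are Lipschitz in $\lambda$. So by \eqref{Om} the map $\lambda\mapsto\Omega^2$ is increasing and bi-Lipschitz near $0$, and we may use $\Omega$ as the parameter. The bounds $O(\Omega^2)$ follow from $\wn{w(\lambda)-\bar w}\le C\lambda$, \eqref{resc} and \eqref{mono}.

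On $B_{r_*}$ the right-hand sides of \eqref{red} are uniformly H\"older continuous. So $u\to\bar u$ in $C^2$ near the origin as $\lambda\to0$. The Hessian of $\bar u$ at $0$ is negative definite, and $\nabla u(0)=0$ by symmetry. Hence $\partial_ru<0$ for $0<r\le R$ when $\lambda$ is small. The last assertion of the theorem is Schauder's estimate. $\square$

\section{A priori estimates}

In this section stars with $\Omega\ge0$ are written in the normalization \eqref{AF}. Put $\mathcal L=\triangle_3+\nabla b\cdot\nabla=e^{-b}\dv_3(e^b\nabla\,\cdot\,)$, $B=e^b$ and $W=16\pi e^{2\mu}P$. Then
\begin{equation}\label{basic}
\mathcal L\nu=S,\qquad\triangle_4B=WB,\qquad0\le W\le\tfrac43S,\qquad|\triangle\zeta|\le\tfrac32S+|\nabla\nu|^2 .
\end{equation}
By the maximum principle $\nu\le0$, $B\le1$ and $0\le\omega\le\Omega$.

We use two classical results.

{\bf (G)} \cite{LSW} The Green function of a symmetric, uniformly elliptic operator in divergence form on $\RR^n$, $n\ge3$, lies between two positive multiples of $|x-y|^{2-n}$, which depend only on $n$ and the ellipticity. A nonnegative supersolution dominates the Green potential of its source.

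{\bf (Q)} \cite[Chapters 3, 5]{AIM} A $K$-quasiregular map $\mathcal T$ of the plane with $\mathcal T(x)=x+o(|x|)$ at infinity is a quasiconformal homeomorphism. There is $C=C(K)$ such that $|x-y|\le2|x-y'|$ implies $|\mathcal Tx-\mathcal Ty|\le C|\mathcal Tx-\mathcal Ty'|$.

\subsection{The lapse controls the metric}

\begin{Proposition}\label{Plapse}
If a star satisfies $\nu\ge-m$, then
\begin{gather}
|b|+|\zeta|\le C,\qquad\varpi\omega\le C\quad\text{on }\RR^3,\qquad\varpi\Omega\le C\quad\text{on }D,\label{ap1}\\
\sup_{x\in\RR^3}\int_{\RR^3}\frac{(S+|\nabla\nu|^2)(y)}{|x-y|}\,dy\le C,\label{ap2}
\end{gather}
where $C$ depends only on $m$.
\end{Proposition}

{\bf Proof.} The difficulty is that the ellipticity of $e^b\mathcal L$ is not controlled until $B$ is bounded below. We first find co-ordinates in which it is. Let $\mathbb H=\{\varpi>0\}$.

\emph{Step 1.} Solve $\mathcal L\varphi=-W$ on $\RR^3$ with $\varphi\to0$ at infinity. Then $\varphi\in C^1$ and $r\nabla\varphi\to0$. By \eqref{basic} and the maximum principle, $0\le\varphi\le-\frac43\nu\le\frac43m$.

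The planar field $\nabla\Pi+\Pi\nabla\varphi$ is divergence free, by \eqref{eqPi}. So, with $X_1=\Pi e^\varphi$, there is $X_2\in C^1(\RR^2)$ such that
$$\partial_zX_2=e^{-\varphi}\partial_\varpi X_1,\qquad\partial_\varpi X_2=-e^{-\varphi}\partial_zX_1 .$$
The map $\mathcal T=(X_1,X_2)$ has Jacobian $e^{-\varphi}|\nabla X_1|^2$. It is $e^{4m/3}$-quasiregular, and its differential tends to the identity at infinity. So (Q) applies. The map preserves $\mathbb H$ and the axis, and
$$\int_{\mathbb H}\Pi|\nabla F|^2d\varpi\,dz=\int_{\mathbb H}X_1\big(F_{X_1}^2+e^{-2\varphi}F_{X_2}^2\big)dX_1dX_2 .$$
Regard $(X_1,\phi,X_2)$ as cylindrical co-ordinates on $\RR^3$. Then $-\nu$ is a supersolution, with values in $[0,m]$, of an operator whose ellipticity depends only on $m$. By (G), for every point $x_0$ of the axis,
\begin{equation}\label{KatoT}
\int_{\mathbb H}\frac{(S\Pi)(y)}{|\mathcal Ty-\mathcal Tx_0|}\,dy\le C .
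\end{equation}

\emph{Step 2.} Use polar co-ordinates $(r,\theta)$ about $x_0$. Let
$$\beta(r)=\frac2\pi\int_0^\pi B\sin^2\theta\,d\theta,\qquad\ell(r)=\max_{|y-x_0|=r}|\mathcal Ty-\mathcal Tx_0| .$$
The function $\beta$ is the spherical mean of $B$ in $\RR^4$. It increases from $B(x_0)$ to $1$, and
\begin{equation}\label{beta}
\frac{d\beta}{dr}=\frac2{\pi r^3}\int_{\mathbb H\cap\{|y-x_0|<r\}}W\Pi\varpi\,dy\le\frac C{r^2}\int_{\mathbb H\cap\{|y-x_0|<r\}}S\Pi\,dy .
\end{equation}
Let $|y-x_0|=r$ and $\varpi(y)\ge r/2$. The point of the axis nearest to $\mathcal Ty$ is $\mathcal Ty'$ for some $y'$ on the axis, and $|y-y'|\ge r/2$. Two applications of (Q) give
$$\ell(r)\le C|\mathcal Ty-\mathcal Tx_0|\le C|\mathcal Ty-\mathcal Ty'|=CX_1(y)\le CrB(y).$$
Averaging over such $y$ gives $\ell(r)\le Cr\beta(r)$. Conversely $\Pi\le X_1\le\ell(r)$ on the half circle, so $r\beta(r)\le C\ell(r)$. Thus $\beta(r)\le CB(y)$ for these $y$.

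By \eqref{beta}, the monotonicity of $\beta$ and \eqref{KatoT},
\begin{align*}
-\log B(x_0)&=\int_0^\infty\frac{d\beta}\beta\le C\int_{\mathbb H}S\Pi\int_{|y-x_0|}^\infty\frac{dr}{r^2\beta(r)}\,dy\\
&\le C\int_{\mathbb H}\frac{S\Pi\,dy}{|y-x_0|\,\beta(|y-x_0|)}\le C\int_{\mathbb H}\frac{S\Pi\,dy}{|\mathcal Ty-\mathcal Tx_0|}\le C .
\end{align*}
For arbitrary $y\in\mathbb H$ take $x_0$ to be its projection on the axis. Then $B(y)\ge c\beta(\varpi(y))\ge cB(x_0)\ge c$. So $|b|\le C$.

\emph{Step 3.} Now $e^b\mathcal L$ is uniformly elliptic in the original co-ordinates. Since $\mathcal Le^\nu=e^\nu(S+|\nabla\nu|^2)$, applying (G) to $1-e^\nu$ gives \eqref{ap2}.

For $x,y\in\mathbb H$ put $d_\alpha^2=|x-y|^2+2\varpi_x\varpi_y(1-\cos\alpha)$. Then $d_\alpha\ge\max(\varpi_x,\varpi_y)\sin\alpha$. With $I(x,y)=\int_0^\pi d_\alpha^{-1}d\alpha$, \eqref{ap2} reads
$$\int_{\mathbb H}(S+|\nabla\nu|^2)\,\varpi_yI(x,y)\,dy\le C .$$
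The Dirichlet Green function of $\mathbb H$ is
$$\frac1{2\pi}\int_0^\pi\frac{\varpi_x\varpi_y\sin\alpha}{d_\alpha^2}\,d\alpha\le\frac1{2\pi}\varpi_yI(x,y).$$
As $\zeta$ is bounded and equals $b$ on the axis, \eqref{basic} gives $|\zeta|\le C$.

Finally, \eqref{eqom} is the uniformly elliptic equation
\begin{equation}\label{om5}
-\dv_5(e^{3b-4\nu}\nabla\omega)=16\pi e^{3b-4\nu+2\mu}\sigma\vartheta .
\end{equation}
In $D$ we have $\varpi\vartheta\le C$, because $v<1$, and $4\pi e^{2\mu}\sigma\le S$. By (G),
$$\omega(x)\le C\int_{\mathbb H}S\varpi_y^2\int_0^\pi\frac{\sin^2\alpha}{d_\alpha^3}\,d\alpha\,dy\le\frac C{\varpi_x}\int_{\mathbb H}S\varpi_yI(x,y)\,dy\le\frac C{\varpi_x}.$$
Since $\Omega=\omega+\vartheta$, this completes \eqref{ap1}. $\square$

\subsection{Compactness}

\begin{Lemma}\label{Lreg}
Let $x\in\overline{\mathbb H}$, $a=1+\varpi(x)$ and $0<\varepsilon\le C$. Suppose that the potentials satisfy, on the disk of radius $2$ about $x$,
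\begin{gather*}
|\nu|+|b|+|\nabla b|\le C,\qquad|\mathcal L\nu|\le C(1+\varpi^2|\nabla\omega|^2),\\
|\omega|+|\dv_5(e^{3b-4\nu}\nabla\omega)|\le\varepsilon/a .
\end{gather*}
Then $\|\nu\|_{C^{1,\alpha}}\le C'$ and $\|\omega\|_{C^{1,\alpha}}\le C'\varepsilon/a$ on the concentric disk of radius $1$, where $\alpha>0$ and $C'$ depend only on $C$.
\end{Lemma}

{\bf Proof.} Let $B^{(n)}_\delta$ be a small ball in $\RR^n$ about an interior point $y$ of the disk. The estimates of De Giorgi and Caccioppoli give $\int_{B^{(5)}_\delta}|\nabla\omega|^2\le Ca^{-2}\delta^{3+2\alpha}$ for some $\alpha\in\,]0,1/2]$. Such a ball contains a fraction of order $(\delta/(\delta+\varpi_y))^{n-2}$ of the rotation orbits near its centre. Hence
$$\int_{B^{(3)}_\delta}\varpi^2|\nabla\omega|^2\le C\frac{(\delta+\varpi_y)^2}{\delta^2}\int_{B^{(5)}_{4\delta}}|\nabla\omega|^2\le C\delta^{1+2\alpha}.$$
By (G), the potential of the restriction of $\mathcal L\nu$ to $B^{(3)}_\delta$ is $O(\delta^{2\alpha})$. De Giorgi's oscillation estimate then shows that $\nu$ is H\"older continuous, with uniform bounds. So the equation for $\omega$ has H\"older coefficients, and \cite[Theorem 8.32]{GT} gives the bound for $\omega$, with a smaller $\alpha$ if necessary. Then $\mathcal L\nu$ is bounded, and the bound for $\nu$ follows. $\square$

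\begin{Proposition}\label{Pcpt}
Let $\rho$ be continuous on $]0,\PO]$, and let $m,\epsilon>0$. The fixed points $(w,\lambda)\in\mathfrak O$ of $\mathcal F$ whose stars satisfy
$$\nu\ge-m\quad\text{on }\RR^3,\qquad u+|\nabla u|_g\ge\epsilon\quad\text{on }\overline D$$
lie in a compact set of fixed points in $\mathfrak O$.
\end{Proposition}

{\bf Proof.} Constants may now depend on $m$, $\epsilon$ and the equation of state. Proposition \ref{Plapse} applies.

\emph{Step 1: the velocity.} The constant in \eqref{Ber} is $u(0)+\nu(0)\ge-m$. So $-\frac12\log(1-v^2)\le\uO+m$ in $D$, and $\sigma\le C$. By \eqref{basic}, $b$ is bounded in $C^{1,\alpha}$ on all unit disks.

\emph{Step 2: the angular velocity.} The equations \eqref{eqPi}--\eqref{eqom} and \eqref{Ber} imply that in $D$, with $\mathsf y=e^{2\nu}/\Pi$,
$$\mathcal Lu=-4\pi e^{2\mu}(\rho+3P)+\frac{|2v\nabla\mathsf y+(1+v^2)\nabla\omega|^2}{2\mathsf y^2(1-v^2)^2}\ge-C .$$
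This is the equation for the corotating potential $F'=\text{Const.}-u$ in \cite[Proposition 1]{M18}. Let $\varpi_D=\max_{\overline D}\varpi$. If $\varpi_D$ is below a small constant, then $\mathcal L\varpi^2=4+2\varpi\partial_\varpi b\ge2$ in $D$. The maximum principle for $u+C\varpi^2$ then gives $\uO\le C\varpi_D^2$. So $\varpi_D\ge c$ in any case, and \eqref{ap1} gives $\Omega\le C$.

It follows that $(1+\varpi)\omega\le C$ everywhere and $(1+\varpi)\Omega\le C$ on $D$. By \eqref{om5}, Lemma \ref{Lreg} applies on every disk. Consequently $u$ is bounded in $C^{1,\alpha}$ on balls of a fixed radius about the points of $\overline D$.

\emph{Step 3: the size.} At $x\in\overline D$ either $u\ge c$ or $|\nabla u|\ge c$. In the second case move a fixed small distance in the direction of $\nabla u(x)$. In both cases we find, within distance $1$ of $x$, a ball of fixed radius in $D$ on which $u\ge c$. There $\rho\ge c$, so
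$$\int_{|y-x|<1}S\,dy\ge c\qquad\text{for all }x\in\overline D .$$
Let $r_D=\max_{\overline D}r$. As $D$ is connected and contains the origin, it meets the spheres $r=3i$ for all integers $0\le i<r_D/3$. Now \eqref{ap2} at the origin gives $\sum_{i<r_D/3}(3i+1)^{-1}\le C$. Hence $r_D\le C$.

\emph{Step 4: decay.} Outside a fixed ball $B$ is harmonic in $\RR^4$, so $|\nabla b|\le C\langle r\rangle^{-3}$. By \eqref{om5} and (G), $\omega\le C\langle r\rangle^{-3}$. At a distant point of radius $r$, rescale the disk of radius $r/4$ to radius $2$ and multiply $\omega$ by $r/8$. This preserves the vacuum equations, and Lemma \ref{Lreg} applies with $\varepsilon=Cr^{-2}$. So $|\nabla\omega|\le C\langle r\rangle^{-4}$ and $S\le C\langle r\rangle^{-6}$. By (G) and interior estimates, $|\nabla\nu|\le C\langle r\rangle^{-2}$.

The function $e^\tau$ is a positive solution of the linear equation \eqref{eqom} on $\RR^5$, equal to $1$ at the origin. By Harnack's inequality $\tau$ is bounded on a fixed ball containing $D$. By (G), $0\le e^{\tau_\infty}-e^\tau\le C\langle r\rangle^{-3}$. With the maximum principle outside the ball and interior estimates, this gives $|\tau|\le C$ and $|\nabla\tau|\le C\langle r\rangle^{-4}$.

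\emph{Step 5: passage to the limit.} Return to the normalization of \S2, in which $b(0)=0$ and $\nu(0)=-u(0)\in[-\uO,0]$. The constants $b_\infty,\nu_\infty$ of \eqref{resc} are bounded, so all our estimates persist, and $\lambda\le C$ by \eqref{Om}. The right-hand sides of \eqref{red} are bounded by $C\langle r\rangle^{-j}$. By Lemma \ref{Lpot}(i), every sequence of our fixed points has a subsequence $(w_i,\lambda_i)$ which converges to some $(w,\lambda)$.

We check that the limit is admissible. Since $\nabla u_i(0)=0$, we have $u_i(0)\ge\epsilon$, so $\Psi(0)<1$. Every compact connected subset of $D$ containing the origin lies in $D_i$ for large $i$. So $D$ is bounded, and $\Psi\ge e^{-2\uO}$ on $\overline D$. A point of $\partial D$ is a limit of points $x_i\in D_i$ with $u_i(x_i)\to0$. For large $i$ we have $|\nabla u_i(x_i)|\ge c$, so $\nabla\Psi\ne0$ on $\partial D$. Thus $(w,\lambda)\in\mathfrak O$. Condition \eqref{null} holds because $\rho$ is continuous for $u>0$, so the limit is a fixed point. $\square$

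\section{Continuation of the solutions}

{\bf Proof of Theorem \ref{T2}.} Under the assumption of the theorem, $\mathcal F$ is continuous and locally compact on all of $\mathfrak O$. So its set $\Sigma$ of fixed points is locally compact. Let $\mathcal C$ be the component of $\Sigma$ containing $(\bar w,0)$. It contains the curve constructed in \S5. Its points are stars with maximal pressure $\PO$, and $\overline D$ is a ball for each of them, because its type is locally constant.

Suppose that (a), (b) and (c) all fail. By Proposition \ref{Pcpt}, $\mathcal C$ is compact.

We claim that $(\bar w,0)$ is the only point of $\mathcal C$ with $\lambda=0$. Such a point is a static star, and it is spherical since (c) fails. Its centre is the origin, by the axial and equatorial symmetries, and its central pressure is the maximal one, $\PO$. So it is the star of (S). Its co-ordinates $(\varpi,z)$ and the isotropic ones are conformal co-ordinates on the same meridian half plane, with the same origin and the same point at infinity. They therefore differ by a dilation, up to $z\mapsto-z$, and the normalization fixes the dilation. Finally $\tau=\bar\tau$, by the maximum principle for \eqref{eqom}. This proves the claim.

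By Proposition \ref{Pinj}, $(\bar w,0)$ is isolated in $\Sigma\cap\{\lambda=0\}$. A compact component of a locally compact metric space has arbitrarily small neighbourhoods which are both compact and open. So there is a bounded, relatively open set $\mathcal U\supset\mathcal C$ with the following properties: its closure lies in $\mathfrak O$, the map $\mathcal F$ is compact on this closure, the relative boundary of $\mathcal U$ does not meet $\Sigma$, and $(\bar w,0)$ is the only point of $\Sigma\cap\mathcal U$ with $\lambda=0$.

By homotopy invariance, the degree of $\mathcal G(\cdot,\lambda)$ on the slice $\{w:(w,\lambda)\in\mathcal U\}$ does not depend on $\lambda$. It is odd for $\lambda=0$ by \eqref{deg}. It is zero for large $\lambda$, when the slice is empty. This contradiction proves the theorem. $\square$

\section{Discussion}

The equation of state does not appear in \eqref{key}. This is why no static star is exceptional in Theorem \ref{T1}. In particular the theorem holds at the turning points of the mass and beyond them, since we prescribe the pressure and not the mass.

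The proof of Theorem \ref{T2} shows that no further kind of breakdown can occur by itself. As long as the lapse and $u+|\nabla u|_g$ stay away from zero, the radius, the angular velocity and the Lorentz factor stay bounded, and the metric stays uniformly regular.

One would like to prove that (a) always occurs, and that it occurs at the equator. This is what the computations for homogeneous stars show \cite{SA}. We have not proved it. Our condition (a) would also be met by a pinching of the surface elsewhere, or by the opening of a cavity. As for (b), black hole limits are found for rotating disks and rings \cite{Meinel}. To exclude them here one would need a lower bound of Buchdahl type for the lapse of a rotating ball of bounded pressure, and we do not know one. We also do not know whether $\mathcal C$ is a curve.

\begin{thebibliography}{99}
\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton University Press, 2009.
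\bibitem{BW} J. M. Bardeen and R. V. Wagoner, Relativistic disks. I. Uniform rotation, Astrophys. J. 167 (1971), 359--423.
\bibitem{Deim} K. Deimling, \emph{Nonlinear Functional Analysis}, Springer, 1985.
\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.
\bibitem{Gour} \'E. Gourgoulhon, An introduction to the theory of rotating relativistic stars, arXiv:1003.5015.
\bibitem{Hartle} J. B. Hartle, Slowly rotating relativistic stars. I. Equations of structure, Astrophys. J. 150 (1967), 1005--1029.
\bibitem{Heilig} U. Heilig, On the existence of rotating stars in general relativity, Comm. Math. Phys. 166 (1995), 457--493.
\bibitem{LSW} W. Littman, G. Stampacchia and H. F. Weinberger, Regular points for elliptic equations with discontinuous coefficients, Ann. Scuola Norm. Sup. Pisa 17 (1963), 43--77.
\bibitem{M98} T. Makino, On spherically symmetric stellar models in general relativity, J. Math. Kyoto Univ. 38 (1998), 55--69.
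\bibitem{M18} T. Makino, On slowly rotating axisymmetric solutions of the Einstein-Euler equations, J. Math. Phys. 59 (2018), 102502; arXiv:1705.07392.
\bibitem{M20} T. Makino, On the axisymmetric metric generated by a rotating perfect fluid with the vacuum boundary, arXiv:2008.13179.
\bibitem{MRV} M. Mars, B. Reina and R. Vera, Existence and uniqueness of compact rotating configurations in GR in second order perturbation theory, arXiv:2007.12552.
\bibitem{MuA} A. K. M. Masood-ul-Alam, Proof that static stellar models are spherical, Gen. Relativ. Gravit. 39 (2007), 55--85.
\bibitem{Meinel} R. Meinel, M. Ansorg, A. Kleinw\"achter, G. Neugebauer and D. Petroff, \emph{Relativistic Figures of Equilibrium}, Cambridge University Press, 2008.
\bibitem{Rab} P. H. Rabinowitz, Some global results for nonlinear eigenvalue problems, J. Funct. Anal. 7 (1971), 487--513.
\bibitem{RS} A. D. Rendall and B. G. Schmidt, Existence and properties of spherically symmetric static fluid bodies with a given equation of state, Class. Quantum Grav. 8 (1991), 985--1000.
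\bibitem{SA} K. Sch\"obel and M. Ansorg, Maximal mass of uniformly rotating homogeneous stars in Einsteinian gravity, Astron. Astrophys. 405 (2003), 405--408.
\bibitem{SW} W. A. Strauss and Y. Wu, Rapidly rotating stars, Comm. Math. Phys. 368 (2019), 701--721; arXiv:1804.05413.
\bibitem{Wiseman} T. Wiseman, Static axisymmetric vacuum solutions and non-uniform black strings, Class. Quantum Grav. 20 (2003), 1137--1175.
\end{thebibliography}

\end{document}
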